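# An HNN extension of a free group with PSPACE-complete word problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an HNN extension of a finitely generated free group, over finitely generated subgroups, whose word problem is PSPACE-complete. This settles a problem of Lohrey. The construction also gives a cocompact lattice in a product of two trees, hence a biautomatic CAT(0) group, with P-complete word problem, PSPACE-complete conjugacy problem, EXPTIME-complete compressed word problem and exponential conjugator length.

## 1. Introduction

### Previous work

Let $F$ be a finitely generated free group and $\varphi:A\to B$ an isomorphism between finitely generated subgroups. Britton reduction solves the word problem of

$$\langle F,t\mid t^{-1}at=\varphi(a)\ \ (a\in A)\rangle \tag{1}$$

in exponential time. Lohrey [L21] poses the complexity of this word problem as an open problem. Polynomial time is known in the following cases:

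- $\varphi$ is the identity (Waack [Wa]);
- $A=B=F$ (Schleimer [Sch]);
- $A=F$, or $A$ is cyclic (Lohrey [L21]).

I know of no earlier lower bound beyond the $\mathsf{NC}^1$-hardness inherited from free groups [Ro].

There are similar gaps for non-positively curved groups. Automatic groups have quadratic-time word problem [E+]. The question whether it can be P-complete goes back to Cai [Cai]; see [L05]. For CAT(0) groups, the general bounds on conjugator length and on the time needed to decide conjugacy are exponential [BH]; see [BRS] for a recent survey of conjugator length. For fundamental groups of compact special cube complexes, conjugacy takes linear time [CGW].

In the *compressed word problem* the input is given by a straight-line grammar, that is, an acyclic context-free grammar generating one word. This problem is in P for hyperbolic groups [HLS] and virtually special groups [L14]. Hard examples exist among automaton groups and Thompson's groups [WW, BFLW]. To my knowledge none of them is known to be automatic or CAT(0).

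### Results

Completeness refers to polynomial-time many-one reductions, and to logspace reductions in the case of P.

**Theorem A.** *There is a group of the form (1) with PSPACE-complete word problem. There is also an amalgam of two finitely generated free groups over a finitely generated subgroup with PSPACE-complete word problem. Every group of either kind has word problem in PSPACE.*

Such amalgams are asynchronously automatic [BGSS]. So there is an asynchronously automatic group with PSPACE-complete word problem.

Let $\mathrm{CL}(n)$ be the maximum length of a shortest conjugator, over conjugate pairs of total length at most $n$.

**Theorem B.** *There is a group $\Gamma$ acting freely and cocompactly on a product of two locally finite trees such that:*

1. *its word problem is P-complete;*
2. *its compressed word problem is EXPTIME-complete, and so is unconditionally not in P;*
3. *its conjugacy problem is PSPACE-complete, and $\mathrm{CL}(n)=2^{\Theta(n)}$.*

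The group $\Gamma$ is CAT(0), and it is biautomatic by [NR]. Part 1 therefore answers Cai's question. Parts 1 and 2 attain the general upper bounds for automatic groups, and part 3 attains those for CAT(0) groups. I know of no earlier CAT(0) or biautomatic group with NP-hard conjugacy problem or superpolynomial conjugator length.

### Method

The proof of Theorem A shares a theme with Ascari's treatment of equations over free groups [A]. He describes words by grammars, keeps exponentially long words as straight-line grammars, and reduces group-theoretic questions to one test: *does the language of a grammar meet the language of a finite automaton?* In [A, §6.4] he obtains exponentially long equations by repeatedly substituting one-variable words into each other.

Ascari's automata are explicit, so his test takes polynomial time. Our reduction runs in the opposite direction. In one fixed group, a short word names an automaton with exponentially many states. Another short word names the value of a substitution grammar. A commutator then performs the intersection test (Proposition 7).

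Several ideas are borrowed:

- the dictionary between bireversible automata and square complexes [GM];
- automata acting affinely on power series [BDR, SS];
- computing with four-way deterministic tiles [Lu];
- the analogy between compositions of automorphisms and grammars [Sch];
- uncomputation [Be];
- Barrington's commutator trick [Ba], used for related hardness results in [WW, BFLW, KW].

Throughout, $[x,y]=xyx^{-1}y^{-1}$. Permutations act on the right, and endomorphisms act on the left.

## 2. Square presentations

Let $\mathcal H$ and $\mathcal V$ be finite alphabets, called *horizontal* and *vertical*. We write

$$h\xrightarrow{\,u/u'\,}h'\qquad\text{for the equation}\qquad h^{-1}u\,h'=u'.$$

One may read this as a transducer in state $h$ that reads $u$, writes $u'$ and ends in state $h'$. Such equations can be concatenated. Inverting one gives $h'\xrightarrow{u^{-1}/u'^{-1}}h$.

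A set $\mathcal S$ of relations $h\xrightarrow{x/y}h'$, with $h,h'\in\mathcal H$ and $x,y\in\mathcal V$, is *complete* if the four maps sending a relation to

$$(h,x),\qquad(h,y),\qquad(h',x),\qquad(h',y)$$

are bijections $\mathcal S\to\mathcal H\times\mathcal V$. This says that the vertex link of the presentation complex of $\Gamma=\langle\mathcal H\sqcup\mathcal V\mid\mathcal S\rangle$ is complete bipartite. The following is standard [BM, Wi, GM].

**Fact 1.** *If $\mathcal S$ is complete, the universal cover of the presentation complex is the product of the Cayley trees of the free groups $F=F(\mathcal H)$ and $F_{\mathcal V}=F(\mathcal V)$. Both groups embed in $\Gamma$. Every $g\in\Gamma$ has unique expressions $g=wv=v'w'$ with $w,w'\in F$ and $v,v'\in F_{\mathcal V}$. Moreover $|w|=|w'|$, $|v|=|v'|$ and $|g|=|w|+|v|$.*

Thus for $u\in F_{\mathcal V}$ and $w\in F$ there are unique $u\cdot w\in F_{\mathcal V}$ and $w|_u\in F$ with

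$$w^{-1}\,u\;w|_u=u\cdot w .$$

Their lengths are $|u|$ and $|w|$. Uniqueness shows that $u\mapsto u\cdot w$ is a right action of $F$, and that

$$(w_1w_2)|_u=w_1|_u\;w_2|_{u\cdot w_1}.$$

It also shows that $w^{-1}uw\in F_{\mathcal V}$ if and only if $w|_u=w$. In that case $w^{-1}uw=u\cdot w$.

**Lemma 2.** *Let $u\in F_{\mathcal V}$ and let $w$ be a reduced horizontal word with $w^{-1}uw\in F_{\mathcal V}$. Then $w_1^{-1}uw_1=u\cdot w_1$ for every prefix $w_1$ of $w$.*

*Proof.* Write $w=w_1w_2$. Then $w=w|_u=w_1|_u\,w_2|_{u\cdot w_1}$. The two factors have lengths $|w_1|$ and $|w_2|$, so there is no cancellation between them. Hence $w_1|_u=w_1$. ∎

By a *multiple HNN extension* we mean one with finitely many stable letters and finitely generated associated subgroups.

**Lemma 3.** *If $\mathcal S$ is complete, then $\Gamma$ is a multiple HNN extension of $F$.*

*Proof.* Let $Y$ be the graph on $\mathcal V$ with an edge from $x$ to $y$ for each relation $h\xrightarrow{x/y}h'$. Sending this edge to $h$, respectively $h'$, defines two maps from $Y$ to the rose on $\mathcal H$. By completeness both are finite coverings. The presentation complex is the rose with $Y\times[0,1]$ attached along these maps. Van Kampen's theorem gives the claim, with one stable letter per component of $Y$. ∎

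## 3. The group $\Gamma$

Fix three deterministic one-tape Turing machines.

- $M_1$ decides an EXPTIME-complete language in time $2^{n^{O(1)}}$. It never moves left of its starting cell, and it halts there.
- $M_2$ decides a PSPACE-complete language in polynomial space.
- $M_3$ is a binary counter. On inputs of length $j$ it uses $j+O(1)$ cells, runs for at least $2^j$ steps and accepts.

We assume that $M_2$ and $M_3$ erase their tapes before accepting.

Record the machine state in the cell scanned by the head. Choose a prime $p\ge5$ large enough that the possible cell contents of each machine embed in $Q=\mathbb F_p$, with the blank sent to $0$. A step of each machine is then given by a local rule $f:Q^3\to Q$ with $f(0,0,0)=0$. For $M_1$ the rule fixes halting configurations. For $M_2$ and $M_3$ we let it delete an accepting head, so these machines accept exactly when the configuration eventually becomes identically $0$.

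**Horizontal letters.**

- *Pointers* $s_{\ell,a}$, for $\ell\in\{1,2,3,4\}$ and $a\in\mathbb F_3$. Put $s_\ell=s_{\ell,0}$.
- *Gates* $g_{\kappa,r}$, for $\kappa:Q^3\to\mathrm{Sym}(Q)$ and $r\in Q^3$.
- *Idle letters* $c,c_0,\dots,c_4$.
- *Walkers* $\langle a,r,\epsilon,\epsilon'\rangle\in Q\times Q^4\times\mathbb F_2\times\mathbb F_2$.

**Vertical letters.**

- *Cells* $[x,q]$, for $x\in\mathbb F_3^4$ and $q\in Q\cup\{\bot\}$. We call $x_\ell$ the entry on *track* $\ell$, and $q$ the *data*.
- A letter $z$.
- Letters $\mathsf d_x$ for $x\in Q$, letters $\mathsf p_\lambda$ for $\lambda\in Q^4$, letters $\mathsf e_f$ for $f:Q^3\to Q$, and a letter $\#$.

The walkers and the last family of vertical letters are used only in Section 8.

**Relations.** There is one relation for each horizontal letter and each vertical letter read by it.

**(R1)** $s_{\ell,a}\xrightarrow{[x,q]/[x',q]}s_{\ell,\,a+x_\ell}$, where $x'$ is $x$ with $x_\ell$ replaced by $x_\ell-a$.

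**(R2)** If $q\in Q$ and $x_4=0$, then $g_{\kappa,r}\xrightarrow{[x,q]/[x,q]}g_{\kappa,r'}$. Here, for $\ell=1,2,3$, we have $r'_\ell=r_\ell+q$ if $x_\ell\neq0$, and $r'_\ell=r_\ell$ otherwise.

**(R3)** If $q\in Q$ and $x_4\ne0$, then $g_{\kappa,r}\xrightarrow{[x,q]/[x,q']}g_{\kappa,r}$, where $q'$ is the image of $q$ under $\kappa(r)$.

**(R4)** $\langle a,r,\epsilon,\epsilon'\rangle\xrightarrow{\mathsf d_x/\mathsf d_{x-a}}\langle a+x,r,\epsilon,\epsilon'\rangle$.

**(R5)** A walker $\langle a,r,\epsilon,\epsilon'\rangle$ copies each of $\mathsf p_\lambda$, $\#$ and $\mathsf e_f$. It changes its own state as follows.

- At $\mathsf p_\lambda$ it adds $a\lambda$ to $r$.
- At $\#$ it flips $\epsilon$ if $r\neq0$.
- At $\mathsf e_f$ it flips $\epsilon'$ if $r_4\ne f(r_1,r_2,r_3)$.

**(R6)** Every other pair of a horizontal and a vertical letter commutes.

**Lemma 4.** *This set of relations is complete.*

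*Proof.* Consider three kinds of rule on a rectangle $A\times X\subseteq\mathcal H\times\mathcal V$:

- (i) $A$ and $X$ are copies of one field of odd characteristic, and $a\xrightarrow{x/x-a}a+x$;
- (ii) the vertical letter is unchanged and determines a permutation of $A$;
- (iii) the horizontal letter is unchanged and determines a permutation of $X$.

In each case all four maps are bijections onto $A\times X$. In case (i) this holds because the linear forms $a$, $x$, $x-a$, $x+a$ are pairwise independent.

It remains to partition $\mathcal H\times\mathcal V$ into such rectangles. For (R1) and (R4), fix all coordinates except the two being added; this gives kind (i). For (R2) and (R3), fix $\kappa$ and $x$; this gives kinds (ii) and (iii) respectively. For (R5), fix the vertical letter; this gives kind (ii). For (R6), use singletons. ∎

From now on $\Gamma$ is the group with this presentation. By Fact 1 it acts freely and cocompactly on a product of two trees. It is biautomatic [NR], so its word problem is in P [E+]. By decompressing, its compressed word problem is in EXPTIME.

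A *cell word* is a positive word in the cells. Each horizontal letter maps the finite set of cell words of a given length into itself, so $F$ permutes this set. For a cell word $u$, define a finite automaton $\mathcal A_u$ over $\mathcal H^{\pm1}$. Its states are the cell words of length $|u|$, its transitions are given by the action, and $u$ is its initial and only final state.

**Lemma 5.** *$\mathcal A_u$ accepts $w$, that is, $u\cdot w=u$, if and only if $[w,uzu^{-1}]=1$ in $\Gamma$.*

*Proof.* We have $w^{-1}u=(u\cdot w)(w|_u)^{-1}$, and $z$ commutes with $F$. So

$$w^{-1}uzu^{-1}w=(u\cdot w)\,z\,(u\cdot w)^{-1}.$$

The right side and $uzu^{-1}$ are reduced words in the free group $F_{\mathcal V}$. They are equal exactly when $u\cdot w=u$. ∎

## 4. An addressable memory

Fix $d\geq1$. For an *address* $k=\sum_{j<d}b_j2^j$ with $b_j\in\{0,1\}$, put

$$I(k)=\sum_{j<d}(1+2b_j)9^j,\qquad J(k)=\sum_{j<d}(5+2b_j)9^j .$$

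Both numbers lie in $[0,9^d)$, and $I$ is strictly increasing.

For $\mathbf q=(q_k)_{0\le k<2^d}\in Q^{2^d}$, define the *memory word* $u(\mathbf q)$. It has $9^d$ cells, numbered from $0$, and all its track entries are $1$. Cell $I(k)$ has data $q_k$ and is called *register* $k$. All other cells have data $\bot$.

For $\delta\in\mathbb Z^4$ let $P(\delta)=s_1^{\delta_1}s_2^{\delta_2}s_3^{\delta_3}s_4^{\delta_4}$. For addresses $\mathbf k=(k_1,k_2,k_3,k_4)$ with $k_1,k_2,k_3<k_4$, write $J\mathbf k=(J(k_1),\dots,J(k_4))$. Define the *instruction*

$$\mathrm{Ins}(\mathbf k,\kappa)=P(J\mathbf k)\;g_{\kappa,0}\;P(J\mathbf k)^{-1}.$$

**Lemma 6.** *We have $u(\mathbf q)\cdot\mathrm{Ins}(\mathbf k,\kappa)=u(\mathbf q')$, where $\mathbf q'$ is obtained from $\mathbf q$ by applying the permutation $\kappa(q_{k_1},q_{k_2},q_{k_3})$ to $q_{k_4}$.*

*Proof.* Let $L=9^d$. Encode track $\ell$ of a cell word of length $L$ as $X\in\mathbb F_3[\zeta]/(\zeta^L)$, with the entry of cell $i$ as the coefficient of $\zeta^i$. By (R1), $s_\ell$ subtracts from each entry of this track the sum of the earlier entries. It changes nothing else. So it acts by

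$$X\longmapsto X-\frac{\zeta X}{1-\zeta}=\frac{1+\zeta}{1-\zeta}\,X .$$

In a memory word $X=(1-\zeta)^{-1}$. Let $0\le j<L$ have ternary digits $j_\nu$. Since $(1-\zeta)^L=1$, after applying $s_\ell^{\,j}$ the track is

$$(1+\zeta)^j(1-\zeta)^{L-1-j}=\prod_{\nu<2d}\bigl(1+\zeta^{3^\nu}\bigr)^{j_\nu}\bigl(1-\zeta^{3^\nu}\bigr)^{2-j_\nu}.$$

Put $Z=\zeta^{3^\nu}$. For $j_\nu=0,1,2$, the $\nu$-th factor is respectively

$$1+Z+Z^2,\qquad 1-Z^2,\qquad 1-Z+Z^2 .$$

Hence the coefficient of $\zeta^i$ vanishes exactly when $i$ and $j$ have the ternary digit $1$ in a common place. (This is the familiar Sierpiński carpet formed by the Delannoy numbers modulo $3$.)

In ternary, $I$ encodes the bits $0,1$ as $01,10$, and $J$ encodes them as $12,21$. These two-digit blocks have a $1$ in a common place exactly when the encoded bits differ. Therefore, after applying $P(J\mathbf k)$, track $\ell$ is nonzero at register $k$ if and only if $k=k_\ell$.

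Now $g_{\kappa,0}$ reads the word. It ignores cells with data $\bot$. Since $k_1,k_2,k_3<k_4$, by (R2) it reaches register $k_4$ with $r=(q_{k_1},q_{k_2},q_{k_3})$. There it applies $\kappa(r)$ by (R3). It changes no other cell. Finally $P(J\mathbf k)^{-1}$ restores the tracks, because pointers act independently of the data. ∎

A *program* is a product of instructions and their inverses, executed from left to right. An instruction can add to a register any function of at most three earlier registers. With constant $\kappa$, it applies a fixed permutation to a register. Register $0$ serves as a dummy argument.

In particular, a Boolean circuit of fan-in two can be evaluated by a program. Give its gates initially zero registers in topological order, and add to each register the value of its gate.

Instructions and memory words have length $O(9^d)$. This is polynomial in the number $2^d$ of registers.

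**Proof of Theorem B(1).** We reduce from the P-complete circuit value problem. Number the gates, including the constant inputs, $1,\dots,n$ in topological order, with output gate $n$. Take $d$ minimal with $2^d\ge n+2$. Let $C$ be the evaluating program, and let $O$ add register $n$ to register $n+1$.

The program $C$ neither reads nor writes register $n+1$. So on $u=u(\mathbf 0)$ the only effect of $W=COC^{-1}$ is to put the circuit's value in that register. By Lemma 5, $[W,uzu^{-1}]=1$ if and only if the value is $0$. This word can be written in logspace, since all positions and exponents have $O(\log n)$ digits. As P is closed under complement, the word problem is P-hard. ∎

## 5. Grammars inside the group

A *chain grammar* has productions

$$W_m\to v,\qquad W_{i-1}\to v_{i0}\,W_i\,v_{i1}\,W_i\,v_{i2}\,W_i^{-1}\,v_{i3}\,W_i^{-1}\,v_{i4}\quad(1\le i\le m),$$

and start symbol $W_0$. Here $v$ and the $v_{ij}$ are explicit words in the non-idle horizontal letters and their inverses. The symbol $W_i^{-1}$ derives the formal inverse of the word derived by $W_i$. We identify each nonterminal with its word. Thus each production substitutes $W_i$ into a one-variable word with four occurrences of the variable.

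**Proposition 7.** *There is a multiple HNN extension $G_0$ of $F$ with the following property. Given a chain grammar and a cell word $u$, one can compute in polynomial time a word that is trivial in $G_0$ if and only if $\mathcal A_u$ accepts $W_0$.*

*Proof.* Let $\mathcal E$ be the following finite set of endomorphisms of $F$. Each fixes every letter except the one displayed:

$$\psi:\ c\mapsto c_0\,c\,c_1\,c\,c_2\,c^{-1}c_3\,c^{-1}c_4,\qquad \rho_{e,h}:\ e\mapsto eh\quad(e\text{ idle},\ h\text{ non-idle}).$$

The $\rho_{e,h}$ are automorphisms. To see that $\psi$ is injective, let $H=\langle\mathcal H\setminus\{c\}\rangle$. This is a free factor of $F$, hence of $\psi(F)=\langle H,\psi(c)\rangle$. It is a proper one because $\psi(c)\notin H$. So $\psi(F)$ has the same rank as $F$. Since $F$ is Hopfian, $\psi$ is injective. (In the language of [A], the ideal of equations of $\psi(c)$ over $H$ is trivial.)

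Define

$$G_0=\langle\,\Gamma,\ t_\chi\ (\chi\in\mathcal E)\ \mid\ t_\chi\,w\,t_\chi^{-1}=\chi(w)\ \ (w\in F)\,\rangle .$$

This is a multiple HNN extension of $\Gamma$, so it contains $\Gamma$. The new associated subgroups lie in $F$. By Lemma 3, $G_0$ is therefore also a multiple HNN extension of $F$.

For $1\le i\le m$, let $\rho_i$ be the automorphism that sends $c_j\mapsto c_jv_{ij}$ for $0\le j\le4$ and fixes the other letters. It is a product of $\sum_j|v_{ij}|$ maps $\rho_{e,h}^{\pm1}$. The endomorphism $\chi_i=\rho_i\psi\rho_i^{-1}$ fixes all letters except $c$, and

$$\chi_i(c)=c_0v_{i0}\;c\;c_1v_{i1}\;c\;c_2v_{i2}\;c^{-1}\,c_3v_{i3}\;c^{-1}\,c_4v_{i4}.$$

Let $\chi_{m+1}$ send $c\mapsto cv$ and fix the other letters. It is a product of $|v|$ maps $\rho_{c,h}^{\pm1}$.

Put $\widetilde W_i=\chi_{m+1}\chi_m\cdots\chi_{i+1}(c)$. Then $\widetilde W_m=cv$, and $\widetilde W_{i-1}$ is $\chi_i(c)$ with $\widetilde W_i$ substituted for $c$. By downward induction, deleting the idle letters from $\widetilde W_i$ gives $W_i$. Idle letters act trivially on cell words, so $u\cdot\widetilde W_0=u\cdot W_0$.

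Write $\chi_{m+1}\cdots\chi_1$ as above as a product of the maps $\psi$ and $\rho_{e,h}^{\pm1}$. Replace each factor by the corresponding stable letter or its inverse. This gives a word $T$, of length linear in the size of the grammar, with $TcT^{-1}=\widetilde W_0$ in $G_0$. By Lemma 5, the word

$$[\,TcT^{-1},\ uzu^{-1}\,]$$

has the required property. ∎

**Proposition 8.** *Given a chain grammar and a cell word $u$, it is PSPACE-hard to decide whether $\mathcal A_u$ accepts $W_0$.*

*Proof.* It is PSPACE-complete to decide whether a formula

$$\exists b_1\forall b_2\cdots\exists b_{m-1}\forall b_m\ \phi(b_1,\dots,b_m)$$

is false. Put $\phi_m=\phi$ and $\phi_{i-1}(b)=1-\phi_i(b0)\,\phi_i(b1)$ for $b\in\{0,1\}^{i-1}$. Each step applies $\neg\forall$, so two steps apply $\exists\forall$. Hence $\phi_0$ is the truth value of the formula.

Let $\gamma=(0\ 1\ 2)\in\mathrm{Sym}(Q)$. The commutator of $(0\ 1\ 2)$ and $(2\ 3\ 4)$ is a 3-cycle, and all 3-cycles are conjugate. So there are $\alpha,\beta\in\mathrm{Sym}(Q)$ with $[\alpha\gamma\alpha^{-1},\beta\gamma\beta^{-1}]=\gamma^{-1}$. It follows that

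$$\gamma\,[\alpha\gamma^{x}\alpha^{-1},\ \beta\gamma^{y}\beta^{-1}]=\gamma^{1-xy}\qquad(x,y\in\{0,1\}).\tag{2}$$

Use registers $1,\dots,m$ for the variables and the following registers for the gates of $\phi$. Use one further register, the *accumulator*. Take $d$ minimal so that these registers exist. Define the following programs.

- $C$ evaluates the gates of $\phi$.
- $O$ applies $\gamma$ to the accumulator if the output gate's register holds $1$.
- $B_i$ adds $1$ to register $i$.
- $K_\sigma$ applies $\sigma\in\mathrm{Sym}(Q)$ to the accumulator.

The productions

$$W_m\to COC^{-1},\qquad W_{i-1}\to K_\gamma\,\bigl[\,K_\alpha W_iK_\alpha^{-1},\ K_\beta B_iW_iB_i^{-1}K_\beta^{-1}\,\bigr]$$

form a chain grammar that can be computed in polynomial time.

For $b\in\{0,1\}^i$, let $\Omega_b$ be the set of memory words in which $(q_1,\dots,q_i)=b$, the accumulator is arbitrary, and all other registers are $0$. We claim that *$W_i$ preserves $\Omega_b$ and acts on its accumulator by $\gamma^{\phi_i(b)}$.*

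For $i=m$ this holds because $C$ neither reads nor writes the accumulator. Suppose it holds for $i$, and let $b\in\{0,1\}^{i-1}$. Then $\Omega_b=\Omega_{b0}$, and $B_i$ maps this set onto $\Omega_{b1}$ without changing the accumulator. So $W_i$ and $B_iW_iB_i^{-1}$ both preserve $\Omega_b$. They act on it by $\gamma^{\phi_i(b0)}$ and $\gamma^{\phi_i(b1)}$ respectively. Now (2) gives the claim for $i-1$.

Since $\gamma$ moves $0$, the word $W_0$ fixes $u(\mathbf 0)$ if and only if $\phi_0=0$. ∎

## 6. Proof of Theorem A

**Hardness.** By Propositions 7 and 8, the word problem of

$$G_0=\langle F,t_1,\dots,t_k\mid t_i^{-1}at_i=\varphi_i(a)\ \ (a\in A_i)\rangle$$

is PSPACE-hard. So is the word problem of every finitely generated group containing $G_0$.

Let $D=F*F(y_1,\dots,y_k)$, and let $D'=F'*F(y_1',\dots,y_k')$ be a copy of $D$. The subgroups $F$ and $y_i^{-1}Fy_i$ of $D$ generate their free product. Hence the finitely generated subgroup

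$$E=F*y_1^{-1}A_1y_1*\cdots*y_k^{-1}A_ky_k\le D$$

has an embedding $\iota:E\to D'$ that identifies $F$ with $F'$ and sends $y_i^{-1}ay_i$ to $y_i'^{-1}\varphi_i(a)'y_i'$. The resulting amalgam is

$$D*_ED'=\langle F,\ y_i,\ y_i'\mid y_i^{-1}ay_i=y_i'^{-1}\varphi_i(a)y_i'\ \ (a\in A_i)\rangle .$$

The substitution $t_i=y_iy_i'^{-1}$ identifies it with $G_0*F(y_1',\dots,y_k')$. So it contains $G_0$.

Next consider the group

$$\langle D*D',\ t\mid t^{-1}et=\iota(e)\ \ (e\in E)\rangle,$$

which has the form (1). Replacing each generator $b$ of $D'$ by $tbt^{-1}$ identifies it with $(D*_ED')*\mathbb Z$. So it also contains $G_0$.

**Membership in PSPACE.** The last construction embeds every amalgam in the theorem in a group of the form (1). It therefore suffices to treat (1), where $F$ now denotes any finitely generated free group.

The words that are trivial in $F$ form a context-free language [A, §2.3]. Every context-free language is decidable in space $O(\log^2\ell)$ on inputs of length $\ell$ [LSH].

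The free reduction of $a_1\cdots a_\ell$ can be printed in the same space. Start with $i=0$, and find the largest $j\ge i$ with $a_{i+1}\cdots a_j=1$. If $j=\ell$, stop. Otherwise print $a_{j+1}$, set $i=j+1$ and repeat. This erases all loops from a path in the Cayley tree, so the output is the reduced word.

Feeding the reduced word to the Stallings automaton of $A$ decides membership in $A$. Let each edge outside a fixed spanning tree print the $\varphi$-image of its basis element. Then the automaton also computes $\varphi$. The same applies to $B$ and $\varphi^{-1}$.

A *pinch* is a subword $t^{-1}at$ or $tbt^{-1}$, where $a$ and $b$ are words over $F$ representing elements of $A$ and $B$. Let $\mu$ be the map on words that replaces the leftmost pinch by $\varphi(a)$ or $\varphi^{-1}(b)$, and does nothing if there is no pinch. By the above, $\mu$ is computable in space $O(\log^2\ell)$. It multiplies length by at most a constant.

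If $|w|=n$, then $\mu^n(w)$ has no pinch. By Britton's lemma, $w=1$ if and only if $\mu^n(w)$ contains no $t^{\pm1}$ and is trivial in $F$. All intermediate words have length $2^{O(n)}$. We do not store them: when one stage needs an input letter, it reruns the previous stage. Each of the $n+1$ stages uses space $O(n^2)$, so the total is $O(n^3)$. ∎

## 7. Proof of Theorem B(2)

Let $f$ be the local rule of $M_1$. Given an input, choose $N=2^e$, with $e$ polynomial in the input length, such that $M_1$ started at position $2$ uses only positions $2,\dots,N-3$ and halts within $N-1$ steps. Take $d=2e$. For $0\le\tau,i<N$, register $\tau N+i$ will hold the content of position $i$ at time $\tau$.

The word $u(\mathbf 0)$ is derived from $Y_d$ in the following straight-line grammar, where $\mathbf 1=(1,1,1,1)$:

$$Z_0\to[\mathbf 1,\bot],\qquad Y_0\to[\mathbf 1,0],\qquad Z_{j+1}\to Z_j^9,\qquad Y_{j+1}\to Z_jY_jZ_jY_jZ_j^5 .$$

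By repeated squaring, every instruction and every $P(\delta)$ with all $|\delta_\ell|\le9^d$ has a grammar of size $O(d)$.

For $0\le\tau\le N-2$ and $1\le i\le N-2$, let $E(\tau,i)$ be the instruction that adds

$$f(q_{\tau N+i-1},\,q_{\tau N+i},\,q_{\tau N+i+1})$$

to register $(\tau+1)N+i$. We need a small grammar that executes all these instructions in lexicographic order.

Write $w\equiv w'$ if $w$ and $w'$ act identically on all cell words. The letters $s_1,\dots,s_4$ act on separate tracks, so their actions commute. Hence

$$P(\delta)\,\mathrm{Ins}(\mathbf k,\kappa)\,P(\delta)^{-1}\equiv\mathrm{Ins}(\mathbf k',\kappa)\qquad\text{if }\delta=J\mathbf k'-J\mathbf k.\tag{3}$$

Let $\theta_j=P(2\cdot9^j\,\mathbf 1)$. If bit $j$ of $k$ is $0$, then $J(k+2^j)=J(k)+2\cdot 9^j$. So if bit $j$ is $0$ in every address of a program $W$, then $\theta_jW\theta_j^{-1}$ acts as the same program with $2^j$ added to every address.

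**One time step.** Let $R_1$ be the empty word, and put

$$R_{j+1}=R_j\;E(0,2^j-1)\;E(0,2^j)\;\theta_jR_j\theta_j^{-1}\qquad(1\le j<e).$$

By induction $R_j\equiv\prod_{i=1}^{2^j-2}E(0,i)$. Indeed, this product involves only positions below $2^j$, so bit $j$ of each of its addresses is $0$.

The difference $J(\tau N+i)-J(i)$ does not depend on $i\in[0,N)$. Put $\delta=J(\tau N)-J(0)$, $\delta'=J((\tau+1)N)-J(N)$ and $\eta_\tau=P(\delta,\delta,\delta,\delta')$. Then (3) gives

$$S_\tau:=\eta_\tau R_e\eta_\tau^{-1}\equiv\prod_{i=1}^{N-2}E(\tau,i).$$

**All time steps.** Let $T_0$ be the empty word, and put

$$T_{j+1}=T_j\;S_{2^j-1}\;\theta_{e+j}T_j\theta_{e+j}^{-1}\qquad(0\le j<e).$$

By induction $T_j\equiv\prod_{\tau=0}^{2^j-2}S_\tau$. Indeed, this product involves only times below $2^j$, so bit $e+j$ of each of its addresses is $0$. These recursions give a polynomial-size grammar for $T_e$.

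Let $C$ be the word that first writes the nonzero entries of the initial configuration, one instruction each, and then runs $T_e$. Applied to $u=u(\mathbf 0)$, it writes the whole computation table. It neither reads nor writes register $N^2-1$. Let $O$ add $1$ to that register if register $(N-1)N+2$ holds an accepting head. By Lemma 5,

$$[\,COC^{-1},\ uzu^{-1}\,]=1\iff M_1\text{ rejects the input}.$$

A straight-line grammar for this word is computable in polynomial time. Since EXPTIME is closed under complement, the compressed word problem is EXPTIME-hard. The upper bound was noted in Section 3. ∎

## 8. Proof of Theorem B(3)

### Upper bounds

CAT(0) groups have the following property [BH, III.Γ.1.11–1.12]. There is a constant $K$ such that any conjugate words $u,v$ are joined by a chain of conjugations by single generators or their inverses, passing only through elements of length at most $K\max(|u|,|v|)$.

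A shortest such chain has no repetition, so $\mathrm{CL}(n)\le2^{O(n)}$. The chain can be guessed one step at a time in polynomial space. By Savitch's theorem, conjugacy is in PSPACE.

### A shift register

Let $f$ be the local rule of $M_2$ or $M_3$. Let $\omega_0,\omega_1,\ldots\in Q^N$ be the successive configurations on a given input. Pad them so that the first two and last two entries are always $0$. Put $n=N+1$. The concatenation $\sigma_0\sigma_1\sigma_2\cdots=\omega_0\omega_1\cdots$ satisfies

$$\sigma_{j+n}=f(\sigma_j,\sigma_{j+1},\sigma_{j+2})\qquad(j\ge0).$$

So its windows of length $n$ form the orbit of $\xi^*=(\omega_0,0)$ under

$$\Phi(\xi_0,\dots,\xi_{n-1})=(\xi_1,\dots,\xi_{n-1},f(\xi_0,\xi_1,\xi_2)).$$

Let $\mathcal D$ be the undirected graph on $Q^n$ with edges $\{\xi,\Phi(\xi)\}$. Since $\Phi(0)=0$, the quantity $\min\{j:\Phi^j(\xi)=0\}$ is either infinite at both ends of an edge or changes by at most $1$ along it. It therefore equals the distance from $\xi$ to $0$ in $\mathcal D$. We conclude:

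> **(∗)** The vertex $\xi^*$ is connected to $0$ in $\mathcal D$ if and only if the machine accepts. In that case their distance is at least the running time.

### A change of coordinates

For $k\ge1$ and $\mathbf a=(a_0,\dots,a_k)\in Q^{k+1}$, define

$$\partial_-\mathbf a=(a_i-a_{i-1})_{i=1}^k,\qquad\partial_+\mathbf a=(a_i-2a_{i-1})_{i=1}^k .$$

These operators commute, and $\partial_-\mathbf a=\partial_+\mathbf a=0$ forces $\mathbf a=0$. For each $k\ge0$, define a linear map $\Lambda:Q^{k+1}\to Q^{k+1}$ by

$$\Lambda(\mathbf a)=\bigl(\partial_+^{\,j}\partial_-^{\,k-j}\mathbf a\bigr)_{j=0}^k .$$

Then $\Lambda(\partial_-\mathbf a)$ is $\Lambda(\mathbf a)$ without its last entry, and $\Lambda(\partial_+\mathbf a)$ is $\Lambda(\mathbf a)$ without its first entry. By induction on $k$, the map $\Lambda$ is injective, and hence bijective.

Define $\lambda_0,\dots,\lambda_n\in Q^4$ by requiring, for all $\mathbf a\in Q^{n+1}$, that

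$$\sum_{i=0}^na_i\lambda_i=\bigl(\Lambda(\mathbf a)_0,\ \Lambda(\mathbf a)_1,\ \Lambda(\mathbf a)_2,\ \Lambda(\mathbf a)_n\bigr).$$

Call $\mathbf a$ *legal* if this vector $r$ satisfies $r_4=f(r_1,r_2,r_3)$. The edges of $\mathcal D$ are exactly the pairs $\{\Lambda(\partial_-\mathbf a),\Lambda(\partial_+\mathbf a)\}$ with $\mathbf a$ legal.

### The group elements

For $x=(x_1,\dots,x_n)\in Q^n$, put

$$V_x=\mathsf p_{\lambda_0}\,\mathsf d_{x_1}\,\mathsf p_{\lambda_1}\cdots\mathsf d_{x_n}\,\mathsf p_{\lambda_n},\qquad U_x=\#\;V_x\;\mathsf e_f\;V_x^{-1}.$$

The word $U_x$ has length $4n+4$. It is cyclically reduced and contains $\#$ exactly once. Hence distinct words $U_x$ are not conjugate in $F_{\mathcal V}$.

**Lemma 9.** *$U_x$ and $U_{x'}$ are conjugate in $\Gamma$ if and only if $\Lambda(x)$ and $\Lambda(x')$ are connected in $\mathcal D$. Every conjugator has length at least their distance.*

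*Proof.* We first run a walker $h=\langle a,r,\epsilon,\epsilon'\rangle$ over $U_x$. Let $\mathbf a$ be the unique vector with $a_0=a$ and $\partial_-\mathbf a=x$, and put $y=\partial_+\mathbf a$.

1. At $\#$, the walker flips $\epsilon$ if $r\ne0$.
2. On $V_x$, its first coordinate runs through $a_0,\dots,a_n$. It writes $V_y$, because $x_i-a_{i-1}=a_i-2a_{i-1}$. Its second coordinate becomes $r+\sum a_i\lambda_i$.
3. At $\mathsf e_f$, it flips $\epsilon'$ if this vector fails the test in (R5).
4. The letters of $V_x$ neither read nor change the flags $\epsilon,\epsilon'$. So step 2 is also valid with the new flags. Inverting that equation shows that on $V_x^{-1}$ the walker writes $V_y^{-1}$ and returns its first two coordinates to $(a,r)$.

Thus $U_x\cdot h=U_y$. Moreover $h|_{U_x}=h$ if and only if $r=0$ and $\mathbf a$ is legal. Horizontal letters other than walkers commute with $U_x$. This has three consequences.

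- (a) Each horizontal letter maps the finite set $\{U_x\}$ into itself, so this set is $F$-invariant.
- (b) If $\Lambda(x)$ and $\Lambda(y)$ are adjacent in $\mathcal D$, then $U_x$ and $U_y$ are conjugate.
- (c) If $h^{-1}U_xh=U_y$ with $h\in\mathcal H^{\pm1}$, then $\Lambda(x)$ and $\Lambda(y)$ are equal or adjacent. For an inverse letter, exchange $x$ and $y$.

By (b), connected vertices give conjugate elements.

Conversely, suppose $g^{-1}U_xg=U_{x'}$. Write $g=wv$ as in Fact 1, with $w$ reduced. Then

$$w^{-1}U_xw=vU_{x'}v^{-1}\in F_{\mathcal V}.$$

By Lemma 2 and (a), every prefix of $w$ conjugates $U_x$ to some $U_y$. By (c), the corresponding vertices $\Lambda(y)$ trace a path in $\mathcal D$ of length at most $|w|\le|g|$. The last $U_y$ is conjugate to $U_{x'}$ in $F_{\mathcal V}$, so it equals $U_{x'}$. ∎

### Conclusion

Put $x=\Lambda^{-1}(\xi^*)$. The vectors $x$ and $\lambda_i$ are computable in time polynomial in $n$ by linear algebra over $Q$. By (∗) and Lemma 9, $U_x$ is conjugate to $U_0$ exactly when the machine accepts.

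For $M_2$, the number $n$ is polynomial in the input length. So the conjugacy problem of $\Gamma$ is PSPACE-hard.

For $M_3$ on an input of length $j$, we obtain two conjugate words of total length $8j+O(1)$. Every conjugator between them has length at least $2^j$. Hence $\mathrm{CL}(n)=2^{\Theta(n)}$. ∎
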